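\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem*{Main}{Theorem}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{quest}[Thm]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}
\title{Bernoulli geodesic flows and rational Pontryagin classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed connected manifold of dimension at least two whose rational Pontryagin classes vanish carries a smooth Riemannian metric with Bernoulli geodesic flow. This includes all rational homology spheres, all $4$--manifolds that are non-orientable or have signature zero, and all simply connected $5$--manifolds. The metrics are assembled from products of polygons and intervals, and we show that the rational Pontryagin classes are the only obstruction to such a decomposition.
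\end{abstract}

\maketitle

\section{Introduction}

The geodesic flow of a closed negatively curved manifold is ergodic, and even Bernoulli, with respect to Liouville measure \cite{A,OW}. Donnay \cite{D} discovered that there is also an ergodic geodesic flow on the $2$--sphere. It is a long-standing question whether every closed manifold of dimension at least two carries a Riemannian metric with ergodic geodesic flow; see the survey \cite{BM}. The answer is yes for surfaces \cite{D,BG1}, for $3$--manifolds by work of Katok and Burns \cite{KB}, and for products of manifolds of dimension at most three by work of Burns and Gerber \cite{BG2}. Very recently Burns, Gedeon and Ruan \cite{BGR} added all products of spheres to this list.

We answer the question under a single cohomological hypothesis, which holds in each of these cases.

\begin{Main}
Let $M$ be a closed connected smooth manifold of dimension at least two, orientable or not, whose rational Pontryagin classes vanish. Then $M$ has a $C^\infty$ Riemannian metric whose geodesic flow is Bernoulli with respect to Liouville measure. All its Lyapunov exponents transverse to the flow are non-zero almost everywhere.
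\end{Main}

The theorem applies to
\begin{enumerate}
\item all rational homology spheres,
\item all finite free quotients of compact connected Lie groups and of products of spheres,
\item all non-orientable $4$--manifolds and all $4$--manifolds of signature zero,
\item all orientable $5$--manifolds with $b_1=0$,
\end{enumerate}
and to products and connected sums of these. We do not settle the question for the remaining manifolds, such as $\mathbb CP^2$.

Our metrics come from \emph{tilings}. These are decompositions, along orthogonal totally geodesic hypersurfaces, into Riemannian products of intervals and right-angled polygons. Each polygon is negatively curved outside one focusing cap of the kind used by Donnay. A tiling is \emph{mixed} if it has enough polygons to couple all directions (Definition~\ref{def:mixed}). The theorem above follows from the next two. The first also shows that our hypothesis is the exact limit of the method.

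\begin{Main}
A closed connected manifold admits a mixed tiling if and only if its rational Pontryagin classes vanish.
\end{Main}

\begin{Main}
The geodesic flow of a mixed tiling of a closed connected manifold of dimension at least two is Bernoulli, with non-zero transverse exponents.
\end{Main}

In dimension three, tilings are close relatives of the cubulations of Cooper and Thurston \cite{CT}. In general we construct them by cutting submanifolds out of tiled manifolds. The required ambient manifolds come from Becker's splitting of $BO$ \cite{Be} and the plus construction on finite monomial groups, an idea familiar from \cite{HS}. On the dynamical side we use monotone quadratic forms, as in \cite{W,KB}. The induction over subsystems is in the spirit of Sz\'asz's work on orthogonal cylindric billiards \cite{Sz}.

Section~\ref{sec:tile} defines tilings and Section~\ref{sec:exist} constructs them. Section~\ref{sec:jacobi} gives the local theory of their geodesic flows. In Section~\ref{sec:split} we show that almost every geodesic couples all directions, and in Section~\ref{sec:erg} we prove ergodicity. The last section lists some open questions.

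\section{Tiled manifolds}\label{sec:tile}

\subsection{Polygons}
Let $m\ge2$. Glue $m$ Euclidean squares $[0,\frac12]^2$ cyclically around the corner $(0,0)$. The result is a right-angled $m$--gon with unit sides and a cone point at its center.

\begin{Lem}\label{lem:tile}
This $m$--gon has a smooth metric with the following properties.
\begin{enumerate}
\item It has dihedral symmetry and agrees with the flat metric to infinite order along the boundary.
\item Its curvature $K$ is negative at all interior points outside a closed central disk, the \emph{cap}, which is bounded by a geodesic.
\item Every geodesic meeting the open cap enters and leaves it transversely. For a normal Jacobi field $j$, the value of $jj'$ on leaving is at least its value on entering.
\end{enumerate}
\end{Lem}

\begin{proof}
Solve $f'=k^2$, $k'=-\frac23f$ with $f(0)=0$ and $k(0)=1$. Then $f$ is odd, $f^2+k^3=1$, and $k$ changes sign at some first $r_0>0$. The metric $dr^2+f^2d\theta^2$ is smooth and has curvature $\frac43k$. The cap is $\{r\le r_0\}$. Keep $f$ until slightly beyond $r_0$, continue it with $f''>0$ until its slope is $m/4$, and then continue linearly. After scaling, this replaces a small neighborhood of the cone point.

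The function $\psi=\cos\pi x\cos\pi y$ is smooth on the flat $m$--gon minus its center, and
\[
\Delta e^{-C/\psi}=\frac{C\pi^2}{\psi^2}\,e^{-C/\psi}\big((C-2\psi)(\tan^2\pi x+\tan^2\pi y)-2\psi\big).
\]
For large $C$ this is positive at all interior points of the part that is still flat. Cut off $e^{-C/\psi}$ radially in the annulus where $K<0$, obtaining a function $u$. Multiplying the metric by $e^{2\eps u}$, with $\eps$ small, gives (1) and (2).

For (3) we ignore the scaling. The first claim follows from Clairaut's integral. Put $f=\sin\phi$ on the cap, so that $dr=(\cos\phi)^{-1/3}d\phi$. A geodesic entering at $\theta$, at an angle $\alpha$ to the boundary, leaves at $\theta+\Theta(\alpha)$ at the same angle. Comparing with a great circle on the unit sphere gives, for $0<\alpha<\pi/2$,
\[
\Theta(\alpha)=\int_0^\pi(\cos\phi)^{-1/3}\,d\omega,\qquad \cot\phi=\tan\alpha\,\sin\omega .
\]
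Hence $\Theta'\le0$. Up to a common sign, $(j,j')=(-\sin\alpha\,\delta\theta,\delta\alpha)$ at either end. So $jj'$ increases by $-\sin\alpha\,\Theta'(\alpha)(\delta\alpha)^2\ge0$. The other angles follow by symmetry and continuity.
\end{proof}

We call this surface the \emph{polygon} $T_m$. Note that $T_4$ is not the flat square. An \emph{interval} will always have length one.

\subsection{Walls and cells}

\begin{Def}
A tiling of a closed manifold $X$ is a smooth Riemannian metric together with finitely many closed, immersed, totally geodesic hypersurfaces, called walls, such that
\begin{enumerate}
\item the local branches of the walls through any point are mutually orthogonal, and
\item the metric completion of each complementary component, called a cell, is isometric to a product of polygons and intervals.
\end{enumerate}
\end{Def}

Walls may be disconnected or one-sided. The faces of cells are again products of polygons and intervals. At an interior point of a face, $TX$ is the orthogonal sum of the factors of the face and the normal lines of the branches through the point. A polygon factor of an adjacent cell is a factor of the face, or is spanned by a normal line and an interval factor of the face, or is spanned by two normal lines. A polygon remains a factor when we pass to a neighboring cell, unless we cross one of its own sides.

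The pairs consisting of a point and a set of $j$ branches through it form a closed manifold, immersed in $X$ as a totally geodesic submanifold of codimension $j$. We call its components \emph{slices}. Each slice is tiled by the remaining branches.

\begin{Def}\label{def:mixed}
Two walls $W,W'$ are tied if, wherever a branch of $W$ crosses a branch of $W'$, their two normal lines span a polygon factor of some adjacent cell. A tiling is mixed if for any two one-dimensional slices $C,C'$ there are tied walls $W,W'$ such that $C$ crosses $W$ and $C'$ crosses $W'$.
\end{Def}

An embedded wall is vacuously tied to itself. Slices and finite covers of mixed tilings are mixed. The next notion is only needed for the construction.

\begin{Def}
A tiling is local if $X$ is covered by the interiors of compact domains $R_j$, bounded by embedded walls, such that every piece of a wall in $R_j$ is embedded and two-sided. Here a piece is a component of the preimage of $R_j$ in the wall.
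\end{Def}

\subsection{Adding walls}

\begin{Lem}\label{lem:moves}
After changing the metric, we can add any of the following to the walls of a tiling of $X$:
\begin{enumerate}
\item parallel copies of a wall;
\item the rounded boundaries of $A\cap A'$ and $A\cup A'$, where $A$ and $A'$ are domains bounded by transverse embedded walls;
\item the rounded boundary of a thin slab along one side of $W$, where $W$ is an embedded two-sided piece of a wall in a domain $R$ bounded by an embedded wall.
\end{enumerate}
Every new wall is either parallel to an old one or is embedded and two-sided. In particular a local tiling stays local.
\end{Lem}

\begin{proof}
For (1), cut along the wall and insert a band, that is, a flat interval bundle over the wall. Squares and cubes appear where the wall crosses itself. We call this \emph{thickening}. The new metric is smooth by Lemma~\ref{lem:tile}(1).

For (2), let $N=\partial A\cap\partial A'$. After thickening we have new copies of the two walls that cross along the core of a flat tube $N\times[-1,1]^2$. Replace the square by one made of two copies of $T_3$, at opposite corners, and one $T_6$ between them. This resolves the crossing into two disjoint arcs, which give the required walls.

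For (3), let $N=\partial W$. Thicken $\partial R$ and the wall containing $W$. The two bands meet near $N$ in a tube $N\times[0,1]^2$. Inside $R$, widen the band $W\times[0,1]$ to $W\times[0,3]$. Replace the square by a quadrilateral with sides $3,1,1,1$, made of a $T_2$ on the middle third of the long side and a $T_6$. Then $W\times\{1\}$ and $W\times\{2\}$ join up to form the required wall.

In each case we have only stretched collars and replaced a $2$--disk by a $2$--disk in a product. So the new manifold is diffeomorphic to $X$, respecting the old walls.
\end{proof}

These changes can be made in arbitrarily thin tubular neighborhoods. In (2) the outward conormals of the rounded part are then close to positive combinations of those of $A$ and $A'$.

\section{Existence of tilings}\label{sec:exist}

The goal of this section is the following.

\begin{Thm}\label{thm:exist}
A closed connected manifold admits a mixed tiling if and only if its rational Pontryagin classes vanish.
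\end{Thm}

We first show that any hypersurfaces can be turned into walls.

\begin{Lem}\label{lem:cut}
Suppose $X$ has a local tiling, and let $A_1,\dots,A_c\subset X$ be compact smooth domains with boundaries in general position. Then $X$ has a local tiling in which every $\partial A_i$ is a wall.
\end{Lem}

\begin{proof}
Suppose $\partial A_1,\dots,\partial A_{i-1}$ are already walls, and call them marked. Write $A_i=\{f\le0\}$ with $0$ a regular value, and let $H=\partial A_i$. It suffices to add a wall that is carried to $H$ by an ambient isotopy preserving the marked walls.

We use the flat cone coordinates on all polygons. Perturb $H$ so that it is transverse to all intersections of marked walls and loci of cone points. Near each point of $H$ there is then a smooth coordinate vector field $e$, tangent to the marked walls, with $df(e)>0$. A partition of unity combines finitely many such fields into a field $V_0$ on a collar of $H$.

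Let $1/\eps$ be a large even integer. The parallel copies of the walls at distances $\frac\eps2,\frac{3\eps}2,\dots,\frac{1-\eps}2$ cut $X$ into small cells with sides $\eps$. The original walls pass through the middles of small cells. For each small cell whose center $a$ has $f(a)\le0$, form a box $Q_a$ by pushing its facets outward a distance $\delta_a\in(0,\eps/6)$. Choose the $\delta_a$ distinct, with $\delta_b>\delta_a$ whenever $f(b)<f(a)$. The boundary of $\Omega=\bigcup Q_a$ lies within $O(\eps)$ of $H$.

Suppose $p\in\partial\Omega$ lies on a facet of $Q_a$ with outward normal $\nu$, and let $e$ be one of the fields used in $V_0$ at $p$. If $e\cdot\nu<0$, then $\nu=-e$. The center $b=a-\eps e$ then has $f(b)<f(a)$, so $p$ is interior to $Q_b$, which is absurd. Hence $V_0\cdot\nu\ge0$.

The facets and marked walls through $p$ are mutually orthogonal, because the $\delta_a$ are distinct. So there is a field $V_1$, tangent to the marked walls, with $V_1\cdot\nu>0$ for all such $p$ and $\nu$. For small $\eta>0$, the field $V=V_0+\eta V_1$ increases $f$ on the collar and points strictly out of $\Omega$.

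Each $Q_a$ lies in the interior of some $R_j$, and each of its facets lies on a piece, in $R_j$, of a parallel copy of a wall. This piece misses the interior of $Q_a$. Indeed, it does not cross itself, and in the factor normal to the facet the distance to the original walls is extreme on that facet. Apply Lemma~\ref{lem:moves}(3) on the outer side of each such piece, and apply (2) to the union of the resulting slabs. This makes the rounded boundary of $Q_a$ a wall.

Applying (2) to the union of the boxes now gives a wall $H'$ which is a rounding of $\partial\Omega$. If all roundings are sharp enough, $V$ is outwardly transverse to $H'$. Every flow line of $V$ through the collar then crosses each of $H$ and $H'$ exactly once. Flowing along $V$ gives the isotopy.
\end{proof}

A closed submanifold with trivial normal bundle is a union of components of some such intersection $\partial A_1\cap\dots\cap\partial A_c$. Thus we have the following.

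\begin{Cor}\label{cor:sub}
If $X$ has a local tiling, then so does every closed submanifold of $X$ with trivial normal bundle.\qed
\end{Cor}

\begin{Lem}\label{lem:surgery}
If $X$ has a local tiling and dimension $d\ge4$, then surgery on a framed circle $C\subset X$ gives a manifold with a local tiling.
\end{Lem}

\begin{proof}
By Lemma~\ref{lem:cut} we may assume that $C$ is a slice lying in $d-1$ embedded cooriented walls, which induce its framing. Thicken these walls, and round the intersection of the bands by Lemma~\ref{lem:moves}(2). Near $C$ everything is a product with $C$. So we get a tube about $C$ bounded by a wall $C\times S$, with a product tiling, where $S$ is a $(d-2)$--sphere with embedded two-sided walls. We replace the tube by $D^2\times S$. We must continue the walls that cross $C$ by curves in $D^2$.

For each component $I$ of $R_j\cap C$, draw a curve parallel to $I$ cutting off a collar region $D_I\subset D^2$. These curves continue $\partial R_j$. Thicken every other wall crossing $C$, and at each crossing join its two copies by a short arc. Add a circle bounding a disk $D_0$ such that the interiors of $D_0$ and the $D_I$ cover $D^2$. Add further circles, in general position, until all regions are disks with at least two sides. Making each region a polygon gives a tiling of the surgered manifold.

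For locality, use $D_0\times S$ and the domains obtained from the $R_j$ by removing the tube and adding the $D_I\times S$. The only pieces that have been joined are parallel copies of one another, tubed together. These are still embedded and two-sided.
\end{proof}

Next we need a supply of tangent bundles. Let $D_q\subset O(2)$ be the dihedral group of order $2q$, and let $G_{q,k}=D_q\wr S_k\subset O(2k)$. We write $BG^+$ for the plus construction with respect to the maximal perfect subgroup of $G$. The standard representation of $G_{q,k}$ gives a class $\rho\in\widetilde{KO}(BG_{q,k}^+)$.

\begin{Lem}\label{lem:torsion}
Let $Y$ be a finite connected complex. Every torsion class $\xi\in\widetilde{KO}(Y)$ is the pull-back of $\rho$ under a map $Y\to BG_{q,k}^+$, for some $q$ and $k$.
\end{Lem}

\begin{proof}
Write $\{Y,Z\}$ for the group of stable pointed maps. Becker \cite{Be} proved that the homomorphism $\{Y,BO(2)\}\to\widetilde{KO}(Y)$ defined by the reduced universal plane bundle is onto. Both groups are finitely generated of rank $\sum_{i>0}b_{4i}(Y)$. So any preimage $x$ of $\xi$ is torsion.

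Let $D=\bigcup_qD_q$, as a discrete group. The homotopy fiber of $BD\to BO(2)$ is a $K(\Q,1)$, so this map is an isomorphism on mod $p$ homology for all $p$. Its stable cofiber is therefore rational. Hence $x$ lifts to $\{Y,BD\}$, and by compactness to some $\{Y,BD_q\}$.

The stable splitting $y\mapsto[y]-[*]$ turns this lift into a map from $Y$ to the zero component of $\Omega^\infty\Sigma^\infty(BD_{q+})$. By the Barratt--Priddy--Quillen theorem \cite{Se,MS}, this space is the group completion $\Z\times BG_{q,\infty}^+$ of $\coprod_kBG_{q,k}$. The infinite loop map to $\Z\times BO$ that extends the plane bundle is the group completion of $\coprod_kBG_{q,k}\to\coprod_kBO(k)$. So our map pulls $\rho$ back to $\xi$. By compactness it factors through a finite $k$.
\end{proof}

\begin{Lem}\label{lem:mix}
A manifold with a local tiling has a mixed tiling.
\end{Lem}

\begin{proof}
Apply Lemma~\ref{lem:moves}(3) to every piece of every original wall in every $R_j$. Now every one-dimensional slice crosses an embedded two-sided wall. To see this, note that it crosses some wall. If that wall is not embedded and two-sided, it is a parallel copy of an original wall, and we may take the crossing point to be interior to some $R_j$. The slice then runs straight across all the parallel copies of that piece, and so crosses the wall bounding its slab.

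List the embedded two-sided walls. For each pair in the list, thicken both walls and replace the flat square factor, in the intersection of the two new bands, by $T_4$. This ties a parallel copy of one wall to a parallel copy of the other. Parallel copies are crossed by the same slices, so the result is mixed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
The Pontryagin forms of a product of surfaces and intervals vanish, so the condition is necessary.

Conversely, suppose the rational Pontryagin classes of $M^n$ vanish. Then the reduced class of $TM$ is torsion. Lemma~\ref{lem:torsion} represents it by a map $M\to BG^+$, where $G=G_{q,k}$. Let $K$ be a finite $(n+2)$--skeleton of $BG$. Then the map deforms into $K^+$.

Let $B$ be the boundary of a regular neighborhood of $K$ in a Euclidean space of large dimension. It is stably parallelizable, contains a copy of $K$, and has fundamental group $G$. Apply Corollary~\ref{cor:sub} to $B$ inside a cubulated torus, and then Lemma~\ref{lem:cut}. We obtain a tiling of $B$, with embedded two-sided walls, in which the walls bound balls whose interiors cover $B$.

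Let $D_q$ act on $S^2$ fixing the poles. Choose an invariant family of round circles, in general position and missing the poles, which cuts $S^2$ into disks. Making these disks into polygons gives an invariant tiling. The flat bundle
\[
X=\widetilde B\times_G(S^2)^k
\]
is then tiled, and the preimages of the balls show that this tiling is local. Embed $K$ in $X$ using the section given by the north poles. Then $TX|_K$ is stably $\rho$.

Choose disjoint circles in $X$, missing $K$, which normally generate the maximal perfect subgroup of $G$. They are orientation preserving, so their normal bundles are trivial. Surgery on them gives a manifold $X'$, which has a local tiling by Lemma~\ref{lem:surgery}. The inclusion $K\to X'$ kills the perfect subgroup, so it extends over $K^+$. Since $K\to K^+$ is a homology isomorphism, $TX'$ pulls back stably to $\rho$ on $K^+$.

We now have a map $M\to X'$ which pulls $TX'$ back stably to $TM$. Approximate it by an embedding of $M$ in the product of $X'$ with a torus of large dimension. The normal bundle is stably trivial of large rank, hence trivial. Corollary~\ref{cor:sub} and Lemma~\ref{lem:mix} finish the proof.
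\end{proof}

\section{Jacobi fields}\label{sec:jacobi}

Let $M$ be a closed connected tiled manifold of dimension $n\ge2$, with geodesic flow $g^t$. We identify $T_v(TM)$ with the Jacobi fields along the geodesic $\gamma$ of $v$. When convenient, subsets of the unit tangent bundle $SM$ are regarded as cones in $TM$. We use Pesin's stable manifold and absolute continuity theorems \cite{BP}.

\subsection{A monotone form}
Call $v\in SM$ \emph{regular} unless it is tangent to a wall, or its component in some polygon factor is zero or is tangent to the boundary of the cap. The regular vectors form an open invariant set. Its complement has codimension at least two, so it is connected. Let $U$ be the open set of regular vectors whose footpoint lies on no cap boundary.

Let $\gamma$ be regular and let $J$ be a Jacobi field along it. In a polygon factor $k$, let $\gamma_k$ be the component of $\gamma$, and let $j_k$ be the component of $J$ normal to $\gamma_k$. Define
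\[
Q_t(J)=\langle J,J'\rangle(t)+\sum_{k\ \mathrm{in\ cap}}\big(j_kj_k'(t_k)-j_kj_k'(t)\big),
\]
where the sum is over the factors in which $\gamma_k(t)$ is in the open cap, and $t_k$ is the time at which it entered. Then $Q=Q_0$ is a continuous quadratic form on $U$, of signature $(n-1,n-1)$ on orthogonal Jacobi fields. We have
\begin{equation}\label{eq:Q}
\frac{dQ_t}{dt}=|J'|^2-\sum_{k\ \mathrm{in\ cap}}j_k'^2-\sum_{k\ \mathrm{not\ in\ cap}}K_k|\gamma_k'|^2j_k^2\ \ge0 .
\end{equation}
By Lemma~\ref{lem:tile}(3), $Q_t$ can only jump upward when $\gamma$ leaves a cap. So $Q_t(J)$ is non-decreasing.

Call $J$ \emph{neutral} if $Q_t(J)$ is constant. For large $-a$ and $b$, the kernel of $Q_b-Q_a\ge0$ is the space of neutral fields. Call a regular vector \emph{strict} if its only neutral fields are the multiples of $\gamma'$. The strict vectors form an open invariant set.

A \emph{block} at an interior point of a cell is a sum of tangent spaces of factors. Let $\gamma$ be a geodesic segment not contained in a wall. A \emph{splitting} of $\gamma$ is a parallel subbundle $E\neq0,TM$ along $\gamma$ that is a block at all points off the walls. Together with $0$ and $TM$, the splittings of a complete geodesic form a finite Boolean algebra. We call its atoms $E_1,\dots,E_r$ the \emph{classes} of $v$, and write $r=r(v)$. A regular vector is \emph{generic} if its geodesic has non-zero velocity in every factor of every cell it passes through. Almost every vector is generic.

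\begin{Lem}\label{lem:neutral}
A neutral field along a regular geodesic is parallel, and in each polygon factor it is proportional to the velocity. If $v$ is generic, its neutral fields are spanned by the components of $\gamma'$ in $E_1,\dots,E_r$.
\end{Lem}

\begin{proof}
Each passage through a polygon includes an interval of times at which $K<0$. By \eqref{eq:Q}, a neutral field has $j_k=0$ on this interval, and hence throughout the passage. Then \eqref{eq:Q} gives $J'=0$.

Suppose $v$ is generic. In each factor, $J$ is some multiple of the velocity. We claim that the factors with a given ratio add up to a parallel subbundle. When $\gamma$ crosses a face, decompose $TM$ into normal lines and factors of the face. A summand with non-zero velocity has the same ratio before and after the crossing.

A summand with zero velocity must be an interval which is a side of a polygon both before and after. These two polygons contain the same normal line, since otherwise some adjacent cell would have both of them as factors. So the ratios agree in this case too. This proves the claim, and $J$ is a combination of the components of $\gamma'$ in the classes. These components are clearly neutral.
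\end{proof}

\subsection{Invariant manifolds}
The next lemma follows the method of \cite{W,KB}. We write $W^u$ and $W^s$ for the weak unstable and stable manifolds.

\begin{Lem}\label{lem:leaves}
Almost every strict vector $w$ has $n-1$ positive and $n-1$ negative exponents. The manifolds $W^u(w)$ and $W^s(w)$ are Lagrangian in $TM$, and their tangent vectors over $U$ have $Q\ge0$ and $Q\le0$ respectively. They are complete in $U$: a path of finite length in one of them, with closure in $U$, converges in that manifold.
\end{Lem}

\begin{proof}
Near a strict vector in $U$ we have $Q_b\ge(1+\eps)Q_a$ on orthogonal fields with $Q_a>0$. Almost every strict orbit visits such a neighborhood with positive frequency. So an $(n-1)$--dimensional space of orthogonal fields grows exponentially, and the symplectic symmetry of the exponents gives the first claim. The manifolds are isotropic, by contraction, and have dimension $n$.

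Vectors tangent to the strong unstable manifold tend to zero along backward returns to $U$. So they have $Q\ge0$. At $w$ they have $Q>0$, since there are strict segments in the past. Adding multiples of $\gamma'$ does not change $Q$. By recurrence there are $\delta,\kappa>0$ with the following property: for arbitrarily large $T$, the strong unstable disk of radius $\delta$ about $g^{-T}w$ lies in $U$, and $Q\ge\kappa^2|\cdot|^2$ on its tangent vectors.

The time coordinate along a path in $W^u(w)$ is the integral of the contact form, so it has finite variation. It therefore suffices to treat a path $c$ in a strong unstable manifold. Discard an initial part of $c$ so that $\int\sqrt{Q(\dot c)}<\kappa\delta/2$. Choose $T$ as above, so large that $g^{-T}c$ starts within $\delta/4$ of $g^{-T}w$. The integral does not increase under $g^{-T}$. Hence $g^{-T}c$ stays in the disk of radius $3\delta/4$ and converges there. The stable case is the same.
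\end{proof}

Let $v\in U$ have its footpoint inside a cell. Suppose that either $v$ is generic, or $v$ is strict, in which case we take $r=1$ and $E_1=TM$. The cell is a product of $r$ pieces tangent to the $E_k$. Near $v$ we choose coordinates
\[
(\alpha,\beta,\zeta)\in\R^r\times\R^r\times\R^{2(n-r)}
\]
on $TM$ as follows. The coordinate $\zeta$ records the oriented geodesic in each of the $r$ pieces, $\alpha_k$ is arc length along the $k$th one, and $\beta_k$ is the change in its speed. Let $u_k$ be the normalized component of $\gamma'$ in $E_k$. We arrange that at $v$ the $\zeta$--directions are the Jacobi fields orthogonal to all the $u_k$.

\begin{Lem}\label{lem:bracket}
For almost all strict $w,w'$ close enough to $v$, the manifolds $W^u(w)$ and $W^s(w')$ contain points with the same $\zeta$--coordinate. These points may be taken in any prescribed neighborhood of $v$.
\end{Lem}

\begin{proof}
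At $v$, the directions $\alpha_k$ and $\beta_k$ are the Jacobi fields $u_k$ and $tu_k$. So on tangent vectors at $v$,
\[
Q_t(\alpha,\beta,\zeta)=\alpha\cdot\beta+t|\beta|^2+Q_t(\zeta).
\]
Choose $a\le-1$, $b\ge1$ and $0<\eps\le\frac12$ such that $g^av,g^bv\in U$ and $Q_b(\zeta)-Q_a(\zeta)\ge4\eps|\zeta|^2$. Put $P(\zeta)=\frac12(Q_a+Q_b)(\zeta)$.

Consider a tangent vector $(0,\beta,\zeta)$ to $W^u(w)$ at a point near $v$. It satisfies $Q_a\ge0$ at that point. By continuity, $a|\beta|^2+Q_a(\zeta)\ge-\eps(|\beta|^2+|\zeta|^2)$, and so
\[
P(\zeta)\ge\eps(|\beta|^2+|\zeta|^2).
\]
For $W^s(w')$ we get $P(\zeta)\le-\eps(|\beta|^2+|\zeta|^2)$ in the same way. Each of these two spaces of tangent vectors has dimension at least $n-r$. Hence each has dimension exactly $n-r$, and $P=|\zeta^+|^2-|\zeta^-|^2$ in suitable linear coordinates.

By completeness, $W^u(w)\cap\{\alpha=\alpha(w)\}$ contains a Lipschitz graph through $w$ over a $\zeta^+$--ball of fixed radius. Its $\zeta^-$--component has Lipschitz constant uniformly less than one. Likewise $W^s(w')$ contains a graph over a $\zeta^-$--ball. When $w$ and $w'$ are close to $v$, the contraction principle gives a common value of $\zeta$.
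\end{proof}

\begin{Cor}\label{cor:local}
Every strict vector has a neighborhood that lies, up to measure zero, in one ergodic component.
\end{Cor}

\begin{proof}
Move the vector along its orbit so that Lemma~\ref{lem:bracket} applies with $r=1$. For almost all nearby $w,w'$, the manifolds $W^u(w)$ and $W^s(w')$ then meet transversely in $SM$. By absolute continuity, the stable holonomy matches a set of positive measure in $W^u(w)$ with one in $W^u(w')$. Hopf's argument shows that Birkhoff averages at $w$ and $w'$ agree.
\end{proof}

\section{Split geodesics}\label{sec:split}

This section and the next prove the following theorem, by induction on $n$.

\begin{Thm}\label{thm:erg}
The geodesic flow of a mixed tiling of a closed connected $n$--manifold, $n\ge2$, is Bernoulli, with non-zero transverse exponents.
\end{Thm}

From now on the tiling of $M$ is mixed. By induction, almost every geodesic is equidistributed in every proper slice and in every connected finite cover of one. For circles this is obvious.

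Let $x$ be inside a cell and let $E\ne0,T_xM$ be a block. Let $u\in E$ and $u'\perp E$ be unit vectors. We identify a neighborhood of the origin in the $(s,t)$--plane with the points $\exp_x(su+tu')$. A \emph{line} $s=h+\lambda t$, with $h$ small and \emph{slope} $\lambda>0$, then determines a geodesic of $M$.

A region of the plane is a \emph{sheet} if this map extends over it as a totally geodesic isometric immersion $\Phi$, along which the parallel transport of $E$ is a block off the walls. In a sheet the walls appear as horizontal and vertical segments. Along a vertical segment the factors in $E$, and the position in them, do not change. The same holds for $E^\perp$ along a horizontal segment.

\begin{Lem}\label{lem:thin}
Suppose $E$ splits the geodesics of two lines for $0\le t<T$, and the horizontal distance between the lines stays less than one. Then the region between them, for $0\le t<T$, is a sheet. The same holds for negative $t$.
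\end{Lem}

\begin{proof}
Suppose the region is a sheet up to height $t_*<T$, and let $\sigma$ be the horizontal segment at that height. All but finitely many $p\in\sigma$ lie on no wall with normal in $E$. Call such a point blocked if $E$ is not a block in the cell entered from $\Phi(p)$ in the direction $\partial_t$. This can only happen if that cell has a polygon factor spanned by a normal line in $E^\perp$ and an interval in $E$. The interval is then a side of the polygon.

As $p$ moves along $\sigma$, the point $\Phi(p)$ moves along this side linearly, with speed at most one. The side has length one and $\sigma$ is shorter. So in one direction $\Phi(p)$ stays in the open side up to and including an endpoint of $\sigma$. The geodesic through that endpoint then enters the polygon, although $E$ splits it. This is a contradiction.

Thus no point is blocked. So $E$ is a block in every cell entered from $\sigma$ between the two lines. In these cells the exponential map is a product, and it extends the sheet beyond $t_*$.
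\end{proof}

\begin{Lem}\label{lem:null}
For almost every $v\in SM$, neither the forward nor the backward half of its geodesic has a splitting. In particular almost every vector is strict.
\end{Lem}

\begin{proof}
Consider the pairs $(v,E)$, where $E$ splits the complete geodesic of $v$. Liouville measure induces a finite invariant measure on this set. Suppose it is non-zero. For almost every pair, $v$ has non-zero components in $E$ and $E^\perp$. So it defines $u$, $u'$ and a line $s=\lambda t$.

By Fubini's theorem, for almost every pair $\lambda$ is a density point of the set of slopes $\lambda'$ for which $E$ splits the line $s=\lambda't$. Fix $R$. For large $T$, the gaps of this set within $2R/T$ of $\lambda$ are shorter than $1/(4T)$. Applying Lemma~\ref{lem:thin} to consecutive slopes gives a sheet containing the disk of radius $R/(2+2\lambda)$ about $(\lambda T,T)$. Almost every pair is recurrent, and $R$ is arbitrary. Passing to the limit, we find that for almost every pair \emph{the whole plane is a sheet}.

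Write the cell containing the footpoint as $\sigma\times\sigma'$, according to $E\oplus E^\perp$. Let $L$ and $L'$ be the slices containing faces of the form $\sigma\times\{\text{vertex}\}$ and $\{\text{vertex}\}\times\sigma'$. The geodesic $\Phi(s,0)$ runs parallel to a geodesic of $L$, and $\Phi(0,t)$ runs parallel to a geodesic of $L'$. For almost every pair these geodesics are dense in $L$ and $L'$.

Since the tiling is mixed, there are tied walls $W$ and $W'$ such that $\Phi(s,0)$ crosses $W$ at some $s_0$, and $\Phi(0,t)$ crosses $W'$ at some $t_0$. Walls are totally geodesic, so $\Phi$ maps $\{s=s_0\}$ into $W$ and $\{t=t_0\}$ into $W'$. The normal of $W$ lies in $E$ and that of $W'$ lies in $E^\perp$. One of the four quadrants at $(s_0,t_0)$ therefore enters a cell with a polygon factor spanned by these two normals. In that cell $E$ is not a block, which is a contradiction.

Thus almost every complete geodesic has no splitting. This is an open condition which is witnessed on a finite segment, so recurrence gives the claim about half geodesics. The last assertion follows from Lemma~\ref{lem:neutral}.
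\end{proof}

\section{Ergodicity}\label{sec:erg}

Suppose the flow is not ergodic. By Corollary~\ref{cor:local} and Lemma~\ref{lem:null}, the strict set is dense and is the disjoint union of two non-empty open invariant sets $A$ and $B$. Put
\[
F=\overline A\cap\overline B .
\]
This set is closed and invariant, and contains no strict vector. Any connected set meeting both $A$ and $B$ meets $F$. By recurrence, $W^u(w)$ and $W^s(w)$ lie in $A$ for almost every $w\in A$, and likewise for $B$.

The regular set is connected, so $F$ contains regular vectors. Let $F_0$ be the set of those with the least number of classes. For a given block, being a splitting is a closed condition. So if $v\in F_0$ has its footpoint inside a cell, all points of $F$ near $v$ lie in $F_0$ and have the same splittings as $v$.

\begin{Lem}\label{lem:generic}
The set $F_0$ contains a generic vector.
\end{Lem}

\begin{proof}
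Suppose not. Over the interior of a cell with an interval factor $e$, consider the hypersurface $H=\{w:\langle w,e\rangle=0\}$. By Baire's theorem and invariance, some non-empty open subset of $F_0$ lies in such an $H$. A proper closed subset of a hyperplane does not separate a ball. So in some ball in $U$ we have $F=H$, with $A$ on one side and $B$ on the other.

First suppose that $e$ does not split some $v\in H$ in this ball. Let $J$ be the Jacobi field with $J(0)=e$ and $J'(0)=0$. This is the Hamiltonian vector of the function $\langle w,e\rangle$, and $Q_0(J)=0$. The parallel transport of $e$ remains an interval factor, orthogonal to $\gamma'$, until it enters a polygon. So $J$ is not neutral, by Lemma~\ref{lem:neutral}.

Reversing time if necessary, we have $Q_b(J)>0$ for some $b>0$. Near $v$, the Hamiltonian vector then makes a definite angle with all stable manifolds. These are Lagrangian, so the gradient of $\langle w,e\rangle$ along them is bounded below. By completeness, the stable manifold of almost every $w$ near $v$ meets $H=F$. This is impossible.

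Hence $e$ splits every vector of $H$ in the ball, and so $r\ge2$ on $F_0$. Let $W$ be the connected cooriented cover of the wall that bounds the cell from below in the direction $e$. Choose a vector of $H$ whose projection $y\in SW$ is generic, has no splitting in $W$, and is equidistributed in both time directions. Since $y$ is dense, there is an immersed product band $W\times[0,1]$ containing our cell. Extend it upward to a maximal product $W\times[0,\ell]$. Lemma~\ref{lem:null} shows that $\ell$ is finite.

By maximality, $W$ has a cell $O$ such that, just above $O\times\{\ell\}$, the direction $e$ lies in a polygon. After flowing we may assume that the footpoint of $y$ is inside $O$. Let $x_0$ be the height of our vector. Write $w(x,\eta)$ for the unit vector at height $x$, with vertical velocity $\eta$ and horizontal part along $y$. For small $\eps,\eta>0$ consider the path
\[
w(x_0,\eta)\to w(\ell+\eps,\eta)\to w(\ell+\eps,-\eta)\to w(x_0,-\eta).
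\]
It consists of regular vectors and joins the two sides of $H$.

Because $y$ has no splitting, a limiting argument shows that the only possible splittings along this path are the line $e$ and its complement. These are not blocks when $x>\ell$. When $x\le\ell$, the geodesic has height in $(\ell,\ell+1)$ during a time interval of length $1/\eta$, within $(\ell+1)/\eta$ of time zero, provided $e$ keeps splitting it. For small $\eta$, equidistribution forces the geodesic of $y$ to visit $O$ during this interval. So $e$ is not a splitting in this case either. Thus $r=1$ along the path. The path therefore misses $F$, which is a contradiction.
\end{proof}

Let $v\in F_0$ have its footpoint inside a cell. Let $E$ be a splitting such that $v$ has non-zero components in both $E$ and $E^\perp$. Each nearby vector defines its own $u$ and $u'$, and hence a two-parameter family of lines $s=h+\lambda t$. We call such a family a \emph{plaque}. The plaques foliate a neighborhood of $v$ smoothly. A \emph{shift} changes $h$ and fixes $\lambda$.

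\begin{Lem}\label{lem:shift}
Near $v$, the set $F$ is invariant under small shifts.
\end{Lem}

\begin{proof}
We claim that no short shift segment near $v$ meets both $A$ and $B$. This suffices, since it makes $\overline A$ and $\overline B$ locally shift invariant.

Suppose some segment does. By openness and Lemma~\ref{lem:null}, we may take it in a plaque where almost no line is split by $E$ in forward time or in backward time. The shift segments with nearby slopes also meet both $A$ and $B$. So for every $\lambda$ in some interval there is a line of slope $\lambda$ in $F$. All these lines are split by $E$, and their values of $h$ differ by less than $\frac12$.

Fix two of these lines. Given $T$, interpolate finitely many others between them, with consecutive slopes differing by less than $1/(2T)$. By Lemma~\ref{lem:thin}, the region between the two fixed lines is a sheet for $|t|<T$. Since $T$ is arbitrary, the entire region between them is a sheet. For an open set of lines in the plaque, either all the forward halves or all the backward halves lie in this region or in the initial cell. So $E$ splits these halves, contrary to the choice of plaque.
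\end{proof}

\begin{Lem}\label{lem:entire}
The whole plane of $v$ is a sheet. In particular $E$ splits every line in the plaque of $v$.
\end{Lem}

\begin{proof}
Let $\lambda$ be the slope of $v$. Consider the $h\ge0$ for which the strip $0\le s-\lambda t\le h$ is a sheet, and all its lines of slope $\lambda$ lie in $F_0$. This set is open in $[0,\infty)$, by Lemma~\ref{lem:shift} applied to the last line, together with Lemma~\ref{lem:thin}.

It is also closed. The limiting line lies in $F$ and is split by $E$. In the strip, the factors in $E$, and the position and velocity in them, depend only on $s$. Those in $E^\perp$ depend only on $t$. So the limiting line is regular and has the same splittings as $v$, and hence lies in $F_0$. Thus the set is all of $[0,\infty)$. Negative $h$ is treated in the same way.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:erg}]
By Lemma~\ref{lem:generic} there is a generic $v\in F_0$. We may assume that $v\in U$ and that its footpoint is inside a cell. It is not strict, so $r=r(v)\ge2$ by Lemma~\ref{lem:neutral}. We use the coordinates of Lemma~\ref{lem:bracket}. The plaques of the splitting $E_k$ are obtained by varying $(\alpha_k,\beta_k)$.

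Lemma~\ref{lem:entire} applies to every point of $F$ near $v$. So a plaque that meets $F$ consists entirely of split vectors. By Lemma~\ref{lem:null}, almost every plaque therefore misses $F$. Since $A$ and $B$ are open, no plaque near $v$ meets both of them.

On the other hand, $v$ lies in the closures of both $A$ and $B$. So Lemma~\ref{lem:bracket} gives $a\in A$ and $b\in B$, near $v$, with the same $\zeta$--coordinate. Pass from $a$ to $b$ by changing one pair $(\alpha_k,\beta_k)$ at a time. After perturbing $a$ and $b$, keeping their $\zeta$--coordinates equal, all the intermediate points are strict. Then some plaque meets both $A$ and $B$. This contradiction proves ergodicity.

The transverse exponents are non-zero by Lemmas~\ref{lem:leaves} and~\ref{lem:null}. Finally, Katok and Burns \cite{KB} proved that a contact flow on a closed manifold is Bernoulli on each ergodic component with non-zero transverse exponents. Geodesic flows are contact flows, so the proof is complete.
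\end{proof}

Theorems~\ref{thm:exist} and~\ref{thm:erg} together give the first theorem of the introduction.

\section{Questions}

A metric that is locally a product of surfaces and intervals has vanishing Pontryagin forms. The remaining manifolds therefore need a new local model.

\begin{quest}
Does every closed manifold with a non-zero rational Pontryagin class carry a metric with ergodic geodesic flow?
\end{quest}

Our metrics contain flat regions, so they are not analytic. On the $2$--sphere analytic examples were found in \cite{BG1}.

\begin{quest}
Can the metrics in the main theorem be chosen real analytic?
\end{quest}

A geodesic flow is a Reeb flow on the unit tangent bundle. This suggests a broader problem.

\begin{quest}
Does every closed connected cooriented contact manifold of dimension at least five have an ergodic Reeb flow?
\end{quest}

\end{document}
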